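\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\m}{\mathrm{m}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}

\title{Bishop's inequality for the mean of a variable curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Bishop's volume comparison theorem remains true when the constant lower Ricci bound is replaced by the mean value of a nonnegative variable bound. A closed Riemannian manifold of dimension $N\geq3$ with $\ric\geq k\geq 0$ satisfies
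\[
\int_M k\,d\vol\leq (N-1)\vol(\mathbb S^N)^{2/N}\vol(M)^{(N-2)/N},
\]
and so does every compact noncollapsed $RCD(k,N)$ space with $k\geq0$. Equality holds only for round spheres, and almost equality implies a sphere theorem. We also obtain local integral bounds for $k$ that need no lower bound on the volume.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The curvature-dimension condition $CD(k,N)$ of Ketterer \cite{Ket} expresses that the Ricci curvature of a metric measure space is bounded below by a function $k$. The purpose of a variable bound is to retain information that a constant cannot carry. The comparison theorems in \cite{Ket} use $k$ through its minima on balls or spheres. On surfaces one can do much better, because the theorems of Gauss--Bonnet and Cohn-Vossen control the \emph{integral} of the curvature. In this article we find the sharp bound for the integral of a nonnegative $k$ in all higher dimensions.

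Write $\sigma_N$ for the volume of the unit sphere $\mathbb S^N$. The classical statement is the following.

\begin{theorem}[Bishop]
A closed Riemannian $N$-manifold with $\ric\geq N-1$ has volume at most $\sigma_N$, with equality only for $\mathbb S^N$.
\end{theorem}

We show that, once the Ricci curvature is nonnegative, the hypothesis is needed only on average.

\begin{theorem}\label{main}
Let $N\geq3$, and let $(X,\de,\m)$ be a closed Riemannian $N$-manifold with $\ric\geq k\geq0$, or more generally a compact noncollapsed $RCD(k,N)$ space with $k\geq0$. Then
\begin{equation}\label{sharp}
\int_Xk\,d\m\leq (N-1)\,\sigma_N^{2/N}\,\m(X)^{(N-2)/N}.
\end{equation}
Equivalently, $\fint_Xk\,d\m\geq N-1$ implies $\m(X)\leq\sigma_N$. Equality in \eqref{sharp} holds if and only if $X$ is a round sphere and $k$ equals its Ricci curvature almost everywhere.
\end{theorem}

For $N=2$ the formula \eqref{sharp} reads $\int k\leq4\pi$. The curvature may vanish on most of the space and concentrate on the rest. The sign condition cannot be dropped, and the mean cannot be replaced by an $L^p$-mean with $p>1$ (Example \ref{examples}).

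Earlier volume bounds with variable curvature are of a different kind. Those of Petersen--Wei \cite{PW} and Aubry \cite{Aub} require the deficit $(N-1-k)_+$ to be small in $L^p$ with $p>N/2$. The averaged bounds of Brown--Freedman \cite{BF} and Kwong \cite{Kwo} are dominated by the places where the curvature is small. The closest result is the sharp theorem of Antonelli and Xu \cite{AX}: if $\gamma=\frac{N-1}{N-2}$ and $\lambda_1(-\gamma\Delta+k)\geq N-1$ on a closed manifold with $\ric\geq k$, then the volume is at most $\sigma_N$. They need no sign condition, and in that generality $\gamma$ cannot be increased. The mean of $k$ is the increasing limit of $\lambda_1(-t\Delta+k)$ as $t\to\infty$. So Theorem \ref{main} says that for $k\geq0$ their conclusion holds with every coefficient, including $t=\infty$.

There is also Yau's problem of bounding curvature integrals under $\ric\geq0$ \cite[Problem 9]{Yau}. For the scalar curvature the expected bound is false \cite{HZ,Xu}; see \cite{NC} for the noncollapsed case and \cite{CuM} for integrals of sums of the lowest Ricci eigenvalues. The preprint \cite{RP} contains an integral bound for the lowest Ricci eigenvalue of noncompact manifolds, and we claim no priority for that case of Corollary \ref{cv}.

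Let us describe the proof of \eqref{sharp}. Instead of an eigenfunction of $-\gamma\Delta+k$ we use a solution of the semilinear equation
\begin{equation}\label{semilinear}
-\gamma\Delta v+kv=(N-1)\lambda\,v^{\frac{4-N}{N-2}},\qquad \min v=1,
\end{equation}
with a constant $\lambda>0$. For this exponent the geodesics of the conformal metric $v^{2\gamma}g$ satisfy a Riccati inequality with constant coefficients. Following them from a minimum point of $v$ bounds $\lambda$ in terms of the volume. Integrating \eqref{semilinear} and using $kv\geq k$ bounds $\int k$ in terms of $\lambda$. Neither step loses anything on the sphere.

On manifolds the Riccati inequality is known. The conformal change goes back to Shen and Ye \cite{SY}. The smooth case of Theorem \ref{weighted} with $b=0$ is the volume comparison of Wylie and Yeroshkin \cite{WY}, written for the conformal metric; compare also \cite{LX}. The weighted volume and the base point at a minimum of $v$ occur in \cite{AX}, and Hong and Wang \cite{HW} combine them with conformal geodesics. What we add is the use of \eqref{semilinear} to reach the mean of $k$, and a proof of the comparison theorem that works on singular spaces. The results are:
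\begin{itemize}
\item A weighted volume comparison on noncollapsed $RCD(k,N)$ spaces (Theorem \ref{weighted}).
\item The sharp inequality \eqref{sharp} (Theorem \ref{meanbishop}), and a bound for the order of the fundamental group (Corollary \ref{pi1}).
\item A local integral estimate (Theorem \ref{local}), with consequences of Bonnet--Myers and Cohn-Vossen type (Corollaries \ref{myers} and \ref{cv}).
\item Rigidity, Gromov--Hausdorff stability and a sphere theorem for \eqref{sharp} (Theorem \ref{stability} and Corollary \ref{sphere}).
\end{itemize}

Section 2 collects the facts that we quote. Section 3 contains the algebra behind the Riccati inequality, and Section 4 the weighted volume comparison. In Section 5 we derive the integral bounds, and in Section 6 we treat equality and almost equality. A reader who only wants \eqref{sharp} for manifolds can skip the second proof in Section 4.

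\section{Preliminaries}

We fix an integer $N\geq3$ and put $n=N-1$ and $\gamma=\frac{N-1}{N-2}$. The volume of the Euclidean unit $N$-ball is $\omega_N$. Integrals are taken with respect to $\m$ unless indicated otherwise.

\begin{definition}
Let $k:X\to[0,\infty)$ be lower semi-continuous. A metric measure space $(X,\de,\m)$ with full support is a \emph{noncollapsed $RCD(k,N)$ space} if $\m=\mathcal H^N$, the Sobolev space $W^{1,2}$ is Hilbert, and the condition $CD(k,N)$ of \cite{Ket} holds.
\end{definition}

A complete Riemannian $N$-manifold is such a space if and only if $\ric\geq k$ \cite[Section 4]{Ket}. \emph{From now on $X$ is a noncollapsed $RCD(k,N)$ space with $k\geq0$ that is either compact or a complete connected smooth manifold without boundary.} In particular, $X$ is $RCD(0,N)$.

\begin{remark}\label{approx}
The condition persists if $k$ is decreased. By monotone convergence it suffices to prove our integral bounds for Lipschitz $k$, and on manifolds for smooth $k$ with compact support.
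\end{remark}

We use the following known facts. In (P2)--(P4) the spaces are compact.

\smallskip
\noindent\textbf{(P1)} The ratio $\Theta_x(r)=\m(B_r(x))/(\omega_Nr^N)$ is continuous, nonincreasing and at most $1$ \cite{Stu,DPG}. Hence $r\mapsto\m(B_r(x))$ is locally Lipschitz with derivative at most $N\omega_Nr^{n}$. Moreover $\Delta\de(x,\cdot)^2\leq2N$ weakly \cite{Gi1}.

\smallskip
\noindent\textbf{(P2)} The functions in $\A=\{f\in D(\Delta):f,\Delta f\in L^\infty\}$ are Lipschitz. The class $\A$ is closed under products and smooth compositions, and it contains cutoff functions for concentric balls \cite{AMS}. The spectrum of $\Delta$ is discrete and the heat kernel is continuous and positive. So for bounded $W$ the operator $-\Delta+W$ has a strictly positive ground state in $\A$.

\smallskip
\noindent\textbf{(P3)} Let $k$ be Lipschitz, and let $f\in\A$ with $\Delta f\in W^{1,2}$. The tangent module has dimension $N$. We have $|\nabla f|^2\in W^{1,2}$, $\nabla|\nabla f|^2=2\Hess f(\nabla f)$ and $\tr\Hess f=\Delta f$ \cite{Gi2,Han,DPG}. Moreover
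\begin{equation}\label{bochner}
\tfrac12\Delta|\nabla f|^2\geq|\Hess f|^2+\langle\nabla f,\nabla\Delta f\rangle+k|\nabla f|^2 .
\end{equation}
Indeed, $CD(k,N)$ implies $CD(k,\infty)$ \cite[Section 4]{Ket}. The latter gives the Bochner inequality with variable $k$ \cite[Theorem 1.1]{BHS}, which improves itself to \eqref{bochner} \cite{Bra}. Differential inequalities such as \eqref{bochner} are tested against nonnegative $\psi\in W^{1,2}\cap L^\infty$, with $\int\psi\Delta F:=-\int\langle\nabla\psi,\nabla F\rangle$. An inequality holds \emph{on a Borel set} if it holds for all such $\psi$ that vanish a.e.\ outside the set.

\smallskip
\noindent\textbf{(P4)} Noncollapsed $RCD(0,N)$ spaces of bounded diameter and fixed volume subconverge in the measured Gromov--Hausdorff sense to a noncollapsed $RCD(0,N)$ space of the same volume \cite{DPG}. The eigenvalues converge. Along a subsequence, each member of an orthonormal eigenbasis converges uniformly and strongly in $W^{1,2}$, with bounded Lipschitz constants, and the limits form an eigenbasis \cite{GMS,AH}.

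\begin{lemma}\label{subsuper}
Let $k$ be as in Remark \ref{approx} and $f\in C^\infty((0,\infty))$. Let $0<v_-\leq v_+$ be a subsolution and a supersolution of $-\gamma\Delta v+kv=f(v)$. Assume that they belong to $\A$ if $X$ is compact, and that they are constant otherwise. Then there is a solution with $v_-\leq v\leq v_+$. It belongs to $\A$ if $X$ is compact, and it is smooth if $X$ and $k$ are smooth.
\end{lemma}

\begin{proof}
Choose $\mu>0$ so large that $t\mapsto f(t)+(\mu-k)t$ is nondecreasing on $[\inf v_-,\sup v_+]$. The map $v\mapsto(\mu-\gamma\Delta)^{-1}(f(v)+(\mu-k)v)$ preserves order. Its iterates starting at $v_-$ increase and stay below $v_+$. Their limit is a solution with bounded Laplacian. In the smooth case apply elliptic regularity.
\end{proof}

\section{A Riccati inequality}

To a positive function $h$, smooth or in $\A$, we associate
\begin{equation}\label{notation}
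v=h^{N-2},\qquad u=h^{N-1},\qquad q=h^{2(N-3)}\Big(k-\gamma\frac{\Delta v}{v}\Big).
\end{equation}
This notation is kept throughout. We have $u=hv$ and $u^{N-2}=v^{n}$. The chain rule gives
\begin{equation}\label{qu}
h^4q=ku^2-u\Delta u+\tfrac1n|\nabla u|^2 .
\end{equation}

\begin{lemma}\label{algebra}
For a unit vector $\nu\in\R^N$ and $Y\in\R$ consider the convex function
\[
P(\xi)=2|\xi|^2-\langle\xi,\nu\rangle^2+\tfrac1n\big(Y-\langle\xi,\nu\rangle\big)^2,\qquad\xi\in\R^N.
\]
\begin{itemize}
\item[(i)] A symmetric matrix $H$ with trace $Y$ satisfies $|H|^2\geq P(H\nu)$.
\item[(ii)] If $Y=h^2z$, then
\[
P(\nabla u)+ku^2-\tfrac12\Delta u^2\geq h^4\Big(q+\frac{z^2}{n}\Big)-z\,\langle u\nu,\nabla h^2\rangle .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The row and column of $H$ that belong to $\nu$ contribute $2|H\nu|^2-\langle H\nu,\nu\rangle^2$. The remaining $n\times n$ block has trace $Y-\langle H\nu,\nu\rangle$.

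(ii) Put $u_\nu=\langle\nabla u,\nu\rangle$. By \eqref{qu} the left hand side equals
\[
h^4q+\tfrac1nY^2-\tfrac2nYu_\nu+\big(1-\tfrac1n\big)\big(|\nabla u|^2-u_\nu^2\big).
\]
The last term is nonnegative, and $\nabla u=nu\nabla h/h$ gives $\frac2nYu_\nu=z\langle u\nu,\nabla h^2\rangle$.
\end{proof}

We integrate the Riccati inequality with the help of
\[
\Phi(z)=\int_0^\pi\Big(\cos t+\frac zn\sin t\Big)_+^{n}\,dt .
\]

\begin{lemma}\label{phi}
The function $\Phi$ is of class $C^2$, and $\Phi,\Phi',\Phi''>0$. Moreover:
\begin{itemize}
\item[(i)] $(n+z^2/n)\,\Phi'-z\,\Phi=1$.
\item[(ii)] $N\omega_N(n/z)^n\,\Phi(z)\to\sigma_N$ as $z\to\infty$.
\item[(iii)] $\Phi(z)\to0$ and $z\Phi'(z)\to0$ as $z\to-\infty$.
\item[(iv)] $\Phi'\leq c_N\Phi$ for a constant $c_N$.
\end{itemize}
\end{lemma}

\begin{proof}
Regularity and signs follow by differentiating under the integral, since $n\geq2$. For $z=n\cot\tau$ with $\tau\in(0,\pi)$ we have $\Phi=(\sin\tau)^{-n}\int_\tau^\pi\sin^nt\,dt$. Thus $d\Phi/d\tau=-z\Phi-1$ and $dz/d\tau=-(n+z^2/n)$, which gives (i). Statement (ii) follows from $\sigma_N=N\omega_N\int_0^\pi\sin^nt\,dt$. Dominated convergence gives $\Phi(-\infty)=0$, and convexity gives $L\Phi'(-L)\leq2\Phi(-L/2)$. This is (iii). Finally $\Phi\geq c/(1+|z|)$, so by (i) the quotient $\Phi'/\Phi=(z+1/\Phi)/(n+z^2/n)$ is bounded.
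\end{proof}

\section{Weighted volume comparison}

\begin{theorem}\label{weighted}
Let $k$ be as in Remark \ref{approx}. Let $h$ satisfy $0<\inf h\leq\sup h<\infty$, and assume that either $X$ and $h$ are smooth, or $X$ is compact and $h\in\A$. Suppose that
\[
q\geq n-bv^2\quad\text{a.e.}
\]
for a constant $b\geq0$. Put $\Lambda=c_Nb$ and $U=\sup u$. Then for every $x_0\in X$
\begin{equation}\label{wv}
\int_Xh^2\,e^{-\Lambda U\de(x_0,\cdot)}\leq\sigma_N\,v(x_0)^{n}.
\end{equation}
\end{theorem}

\begin{proof}[Proof for manifolds]
Let $S$ be the distance from $x_0$ in the complete metric $u^2g$, so that $S\leq U\de(x_0,\cdot)$. Differential operators refer to $g$. Away from $x_0$ and its cut locus, $S$ is smooth and $\nabla S=u\nu$ with $|\nu|=1$. Hence $\Hess S(\nu)=\nabla u$. Put $z=\Delta S/h^2$. Bochner's formula and Lemma \ref{algebra} give
\[
\langle\nabla S,\nabla z\rangle\leq-h^2\big(q+z^2/n\big).
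\]
With Lemma \ref{phi} (i), (iv) and $u^2=h^2v^2$ we obtain
\begin{align*}
\Div\big(e^{-\Lambda S}\Phi(z)\nabla S\big)
&\leq e^{-\Lambda S}h^2\big[-\Phi'(z)(n-bv^2+z^2/n)+z\Phi(z)-\Lambda v^2\Phi(z)\big]\\
&\leq-e^{-\Lambda S}h^2 .
\end{align*}
In polar coordinates $(s,\theta)$ for $u^2g$ write $d\m=J\,ds\,d\theta$. Since $\nabla S=u^2\partial_s$, the inequality reads
\[
\partial_s\big(Ju^2e^{-\Lambda s}\Phi(z)\big)\leq-Je^{-\Lambda s}h^2 .
\]
As $s\to0$ we have $J\sim u(x_0)^{-N}s^n$ and $\Delta S\sim nu(x_0)^2/s$, so $z\sim nv(x_0)^2/s$. By Lemma \ref{phi} (ii),
\[
N\omega_N\,Ju^2\Phi(z)\to\sigma_N\,u(x_0)^{2-N}v(x_0)^{2n}=\sigma_N\,v(x_0)^n .
\]
We integrate in $s$ up to the cut locus, drop the nonnegative boundary term there, and integrate in $\theta$. This gives \eqref{wv}.
\end{proof}

On a singular space we replace $S$ by a vanishing viscosity approximation, to which \eqref{bochner} applies. The first step adapts familiar estimates of Li--Yau and Agmon.

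\begin{proof}[Proof for compact spaces]
Write $\de=\de(x_0,\cdot)$ and $B_t=B_t(x_0)$. Fix $0<a<u(x_0)$ and $\kappa>v(x_0)^2$. Choose $\rho_0>0$ such that $u>a$ and $v^2\leq\kappa$ on $\overline B_{\rho_0}$. Let $r>0$ be so small that, with $s=5Ur$,
\[
a(\rho_0-2r)-s\geq a\rho_0/2 .
\]
Take $\chi\in\A$ with $0\leq\chi\leq1$, $\chi=0$ on $B_r$ and $\chi=1$ outside $B_{2r}$, and put $W=\chi u^2$. Below, $\epsilon>0$ is small. Constants $c,C,M$ and $O(\cdot)$ terms are uniform in $\epsilon$, but may depend on $r$ and on the other parameters.

Let $\varphi>0$ be the ground state of $-4\epsilon^2\Delta+W$ with $\max\varphi=1$, and let $E\geq0$ be its eigenvalue. A test function supported in $B_r$ shows that $E\leq C\epsilon^2$. Put
\[
S=-2\epsilon\log\varphi\geq0,\qquad Y=\Delta S,\qquad z=Y/h^2 .
\]
Then
\begin{equation}\label{viscous}
2\epsilon Y=|\nabla S|^2-W+E .
\end{equation}
Since $\Delta\varphi$ is Lipschitz, (P3) gives $|\nabla\varphi|^2\in W^{1,2}$. Hence $S\in\A$ and $Y,z\in W^{1,2}\cap L^\infty$. By \eqref{bochner} and \eqref{viscous},
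\begin{equation}\label{BY}
\epsilon\Delta Y-\langle\nabla S,\nabla Y\rangle\geq|\Hess S|^2+k|\nabla S|^2-\tfrac12\Delta W .
\end{equation}

\smallskip
\noindent\textbf{1.} \emph{Bounds for $Y$ and $S$.} The right hand side of \eqref{BY} is at least $Y^2/N-C$. Choose $M>0$ with $M^2/N>C$, and test with $\varphi^2(Y-M)_+$. Because $\epsilon\nabla\varphi^2=-\varphi^2\nabla S$, the left hand side becomes $-\epsilon\int\varphi^2|\nabla(Y-M)_+|^2\leq0$. Therefore $Y\leq M$. From \eqref{viscous} and $\int Y=0$ we get
\begin{equation}\label{crude}
z\leq M_1,\qquad\int|z|\leq C,\qquad|\nabla S|^2\leq U^2+2\epsilon M .
\end{equation}
Let $G=a(\min\{\de,\rho_0\}-2r)_+$. Testing the eigenvalue equation with $e^{G/\epsilon}\varphi$ yields
\[
\int\big(W-E-|\nabla G|^2\big)e^{(G-S)/\epsilon}=-4\epsilon^2\int\big|\nabla(e^{G/2\epsilon}\varphi)\big|^2\leq0 .
\]
Outside $B_{2r}$ we have $W-|\nabla G|^2\geq c>0$, and on $B_{2r}$ we have $G=0\leq S$. It follows that $\int e^{(G-S)/\epsilon}\leq C$. The functions $G-S$ are uniformly Lipschitz, so $\max(G-S)\leq o(1)$ as $\epsilon\to0$. In particular, the zeros of $S$ lie within distance $2r+o(1)$ of $x_0$. Together with \eqref{crude} this gives, uniformly on $X$,
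\begin{equation}\label{Sbounds}
G-o(1)\leq S\leq U(\de+2r)+o(1).
\end{equation}
Thus $S<s$ on $\overline B_{2r}$, and $S-s\geq a\rho_0/4$ outside $B_{\rho_0}$.

\smallskip
\noindent\textbf{2.} \emph{The Riccati inequality.} For $L\geq0$ let $D_L=\{z\geq-L\}\setminus\overline B_{2r}$. We claim that on $D_L$
\begin{equation}\label{riccati}
\epsilon\Delta z-\langle\nabla S,\nabla z\rangle\geq h^2\big(q+z^2/n\big)-C_L\,\epsilon\,(1+|\nabla z|).
\end{equation}
On $D_L$ the function $Y$ is uniformly bounded and $W=u^2$ locally. So \eqref{viscous} gives $|\nabla S|=u+O(\epsilon)$. Put $\nu=\nabla S/|\nabla S|$. Differentiating \eqref{viscous} we find
\[
\Hess S(\nu)=\frac{u\nabla u+\epsilon\nabla Y}{|\nabla S|}=\nabla u+O\big(\epsilon(1+|\nabla z|)\big).
\]
The function $P$ of Lemma \ref{algebra} is convex, and its derivative at $\nabla u$ is uniformly bounded on $D_L$. Hence $|\Hess S|^2\geq P(\nabla u)-C_L\epsilon(1+|\nabla z|)$. By Lemma \ref{algebra} (ii), the right hand side of \eqref{BY} is at least
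\[
h^4\big(q+z^2/n\big)-z\langle\nabla S,\nabla h^2\rangle-C_L\epsilon(1+|\nabla z|).
\]
The left hand side of \eqref{BY} equals
\[
h^2\big(\epsilon\Delta z-\langle\nabla S,\nabla z\rangle\big)-z\langle\nabla S,\nabla h^2\rangle+2\epsilon\langle\nabla h^2,\nabla z\rangle+\epsilon z\Delta h^2 .
\]
Division by $h^2$ proves \eqref{riccati}.

\smallskip
\noindent\textbf{3.} \emph{A sharp upper bound for $z$.} For $t>s$ put $F(t)=\frac{n\kappa}{t-s}+A$. There is $A>0$, independent of $r$ and $\epsilon$, such that
\begin{equation}\label{barrier}
v^2F'(S)+q+F(S)^2/n\geq1\quad\text{a.e.\ on }\{S>s\}.
\end{equation}
Indeed, the left hand side is at least $n\kappa(\kappa-v^2)(S-s)^{-2}+q+A^2/n$. The first term is nonnegative in $B_{\rho_0}$, and outside $B_{\rho_0}$ we have $S-s\geq a\rho_0/4$. We claim that
\begin{equation}\label{zbound}
z\leq F(S)\quad\text{a.e.\ on }\{S>s\}.
\end{equation}
Choose $t_1>s$ with $F(t_1)>M_1$. Let $\tilde F\in C^\infty(\R)$ agree with $F$ on $[t_1,\infty)$ and exceed $M_1$ elsewhere. Put $f=z-\tilde F(S)$ and $Z=f_+$. The set $\{Z>0\}$ is contained in $\{S>t_1\}\cap D_0$. On it we have
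\[
z>F(S)>0,\qquad\epsilon\Delta\tilde F(S)=O(\epsilon),\qquad\langle\nabla S,\nabla\tilde F(S)\rangle=h^2v^2F'(S)+O(\epsilon).
\]
So \eqref{riccati} and \eqref{barrier} imply $\epsilon\Delta f\geq c-C|\nabla f|$ on $\{Z>0\}$, with $c>0$. Testing with $Z^j$ gives
\[
\epsilon j\int Z^{j-1}|\nabla Z|^2+c\int Z^j\leq C\int Z^j|\nabla Z|\leq\frac c2\int Z^j+\frac{C^2}{2c}\int Z^j|\nabla Z|^2 .
\]
Since $Z$ is bounded, a sufficiently large $j$ forces $Z=0$. This proves \eqref{zbound}.

\smallskip
\noindent\textbf{4.} \emph{Integration.} Define
\[
\Phi_L(t)=\Phi(t)-\Phi(-L)-\Phi'(-L)(t+L)\ \text{ for }t\geq-L,\qquad\Phi_L(t)=0\ \text{ for }t\leq-L .
\]
Then $0\leq\Phi_L\leq\Phi$ and $\Phi_L'\geq0$, and $\Phi_L''\geq c_L>0$ on $(-L,M_1]$. By Lemma \ref{phi} (iii), $\Phi_L\to\Phi$ and $\Phi_L'\to\Phi'$ uniformly on $(-\infty,M_1]$ as $L\to\infty$.

Let $\delta,\rho>0$ with $(1+\delta)\rho<\rho_0$, and assume that $r$ is so small that $a(\rho-2r)>s$. Put
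\[
\eta=\min\Big\{1,\frac{(\de-\rho)_+}{\delta\rho}\Big\}^2,\qquad\zeta=\eta\,e^{-\Lambda S}.
\]
We test \eqref{riccati} with $\zeta\Phi_L'(z)$. This produces the term $-\epsilon\int\zeta\Phi_L''(z)|\nabla z|^2$. Since $|\nabla\zeta|^2\leq C\zeta$, it absorbs all terms containing $\epsilon|\nabla z|$, up to an error $C_L\epsilon$. For the drift term,
\[
-\int\zeta\langle\nabla S,\nabla\Phi_L(z)\rangle=\int\Phi_L(z)\Big(\zeta h^2z-\Lambda\zeta|\nabla S|^2+e^{-\Lambda S}\langle\nabla\eta,\nabla S\rangle\Big).
\]
Using $q\geq n-bv^2$ and $|\nabla S|=hv+O(\epsilon)$ on $D_L$, we arrive at
\begin{equation}\label{flux}
\int\zeta h^2\,T_L\leq\int\Phi(z)\,u\,|\nabla\eta|+C_L\epsilon,
\end{equation}
where
\[
T_L=\big(n+z^2/n\big)\Phi_L'(z)-z\Phi_L(z)+v^2\big(\Lambda\Phi_L(z)-b\Phi_L'(z)\big).
\]
Fix $\ell>0$. By Lemma \ref{phi} (i), (iv) there are numbers $e_L\to0$, independent of $\epsilon$, such that $T_L\geq1-e_L$ on $\{z\geq-\ell\}$ and $T_L\geq-e_L$ on $\{z<-\ell\}$. The latter set has measure at most $C/\ell$ by \eqref{crude}. We estimate the right hand side of \eqref{flux} by \eqref{Sbounds}, \eqref{zbound} and (P1). Letting $\epsilon\to0$, then $L\to\infty$, and then $\ell\to\infty$, we obtain
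\[
\int\eta h^2e^{-\Lambda U(\de+2r)}\leq\Phi\Big(\frac{n\kappa}{a(\rho-2r)-s}+A\Big)\,N\omega_N(1+\delta)^n\rho^n\sup_{B_{(1+\delta)\rho}}u .
\]
Now let $r\to0$ and then $\rho\to0$. By Lemma \ref{phi} (ii), the left hand side of \eqref{wv} is at most $\sigma_N(1+\delta)^n(\kappa/a)^nu(x_0)$. Finally let $\delta\to0$, $a\to u(x_0)$ and $\kappa\to v(x_0)^2$.
\end{proof}

\section{Geometric consequences}

\begin{theorem}[Bishop's inequality for the mean]\label{meanbishop}
If $X$ is compact, then \eqref{sharp} holds.
\end{theorem}

\begin{proof}
We may assume that $k$ is as in Remark \ref{approx} and does not vanish identically. Then the ground state $\psi$ of $-\gamma\Delta+k$ has a positive eigenvalue.

\smallskip
\noindent\textbf{1.} We solve \eqref{semilinear}. For $N=3$ the equation is linear, and we take a multiple of $\psi$. For $N\geq4$ consider $-\gamma\Delta v+kv=nv^{(4-N)/(N-2)}$. The function $t\psi$ is a subsolution for small $t>0$ and a supersolution for large $t$. Lemma \ref{subsuper} gives a solution, which we divide by its minimum. In both cases we have found $\lambda>0$ and $v=h^{N-2}$ with
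\begin{equation}\label{eqh}
-\gamma\Delta v+kv=n\lambda h^{4-N},\qquad\min h=1 .
\end{equation}

\smallskip
\noindent\textbf{2.} By \eqref{notation}, equation \eqref{eqh} says that $q=n\lambda$. Multiplying the distance by $\sqrt\lambda$ replaces $q$ by $n$ and $\m$ by $\lambda^{N/2}\m$. We apply Theorem \ref{weighted} with $b=0$ at a minimum point of $h$, and get
\[
\lambda^{N/2}\int h^2\leq\sigma_N .
\]

\smallskip
\noindent\textbf{3.} Put $\vartheta=\frac12$ if $N=3$ and $\vartheta=0$ if $N\geq4$. Then $\fint h^{4-N}\leq(\fint h^2)^\vartheta$, by the Cauchy--Schwarz inequality in the first case and by $h\geq1$ in the second. Since $k\geq0$ and $v\geq1$, integration of \eqref{eqh} gives
\begin{equation}\label{chain}
\fint k\leq\fint kv\leq n\lambda\Big(\fint h^2\Big)^{\vartheta}\leq n\Big(\frac{\sigma_N}{\m(X)}\Big)^{2/N}\Big(\fint h^2\Big)^{\vartheta-2/N}.
\end{equation}
The last factor is at most $1$, because $\vartheta<2/N$ and $h\geq1$.
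\end{proof}

\begin{corollary}\label{pi1}
A closed $N$-manifold $M$ with $\ric\geq k\geq0$ and $\fint k\geq N-1$ satisfies $|\pi_1(M)|\vol(M)\leq\sigma_N$.
\end{corollary}

\begin{proof}
The Ricci curvature is positive at some point. Hence the universal cover is compact by the Cheeger--Gromoll splitting theorem. Apply Theorem \ref{meanbishop} to it.
\end{proof}

For the local estimates put
\[
\beta=\max\Big\{0,\frac{N-4}{N-2}\Big\},\qquad\alpha=\frac{1+\beta}{N-1}.
\]
One checks that $\alpha<2/N$. In the rest of this section $c$ and $C$ are positive constants that depend only on $N$.

\begin{theorem}\label{local}
For $o\in X$ and $0<s\leq r\leq\frac1{20}\diam X$,
\[
\int_{B_r(o)}\frac{k}{(\de(o,\cdot)^2+s^2)^{(N-2)/2}}\leq C\,\Theta_o(s)\,\Theta_o(r)^{-\alpha}.
\]
In particular, $\int_{B_r(o)}k\leq Cr^{N-2}\Theta_o(r)^{1-\alpha}$.
\end{theorem}

\begin{proof}
After scaling, $r=1$. We may assume that $k$ is as in Remark \ref{approx} and is supported in $B_1(o)$. Consider
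\begin{equation}\label{eqloc}
-\gamma\Delta v+kv=f(v):=nv^{-\beta}(1-v^2).
\end{equation}
Small positive constants are subsolutions and $1$ is a supersolution. So there is a solution with $0<\inf v\leq v\leq1$. For it, $q=h^{N-4}f(v)\geq n-nv^2$. Theorem \ref{weighted} therefore applies with $b=n$ and $U\leq1$.

\smallskip
\noindent\textbf{1.} Choose $o'$ with $\de(o,o')=3$. Let $\eta$ be a $1$-Lipschitz cutoff that equals $1$ on $B_1(o')$ and vanishes outside $B_2(o')$. Since $k\eta=0$, testing \eqref{eqloc} with $\eta^2/v$ gives
\[
n\int\eta^2\Big(\frac1v-1\Big)\leq\int\eta^2\frac{f(v)}v=\gamma\int\Big\langle\nabla v,\nabla\frac{\eta^2}v\Big\rangle\leq\gamma\int|\nabla\eta|^2 .
\]
Thus $\fint_{B_1(o')}v^{-1}\leq C$, and Jensen's inequality gives $\fint_{B_1(o')}h^2\geq c$. We apply \eqref{wv} at the points of $B_2(o)$ and use (P1). The result is
\begin{equation}\label{vlower}
v_*:=\inf_{B_2(o)}v\geq c\,\Theta_o(1)^{1/n}.
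\end{equation}

\smallskip
\noindent\textbf{2.} With $\de=\de(o,\cdot)$ put
\[
\psi=\Big((\de^2+s^2)^{\frac{2-N}2}-(4+s^2)^{\frac{2-N}2}\Big)_+,\qquad H=\frac{N(N-2)s^2}{(\de^2+s^2)^{(N+2)/2}} .
\]
By Laplacian comparison the function in brackets has Laplacian at least $-H$. Hence also $\Delta\psi\geq-H$ weakly. From $\m(B_t(o))\leq\Theta_o(s)\omega_N\max\{t,s\}^N$ we get $\int\psi+\int H\leq C\Theta_o(s)$. Test \eqref{eqloc} with $\psi$ and use $0\leq1-v\leq1$:
\[
v_*\int k\psi\leq\int f(v)\psi+\gamma\int\langle\nabla(1-v),\nabla\psi\rangle\leq nv_*^{-\beta}\int\psi+\gamma\int H .
\]
So $\int k\psi\leq C\Theta_o(s)v_*^{-1-\beta}$. On $B_1(o)$ we have $\psi\geq c(\de^2+s^2)^{(2-N)/2}$, and \eqref{vlower} completes the proof.
\end{proof}

\begin{corollary}[Bonnet--Myers type estimate]\label{myers}
If $X$ is compact, then
\[
(\diam X)^{2-N\alpha}\,\m(X)^{\alpha}\fint k\leq C .
\]
\end{corollary}

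\begin{proof}
Cover $X$ by $C$ balls of radius $r=\frac1{20}\diam X$. On each of them apply Theorem \ref{local} with $\Theta(r)\leq\m(X)/(\omega_Nr^N)$.
\end{proof}

\begin{corollary}[Cohn-Vossen type estimate]\label{cv}
For every $o\in X$,
\[
\int_Xk\,\de(o,\cdot)^{2-N}\leq C .
\]
\end{corollary}

\begin{proof}
Let $R=\frac1{20}\diam X\in(0,\infty]$. The intervals $I_j=\{t<R:2^{-j-1}<\Theta_o(t)\leq2^{-j}\}$, $j\geq0$, cover $(0,R)$. For $s<r$ in $I_j$, Theorem \ref{local} bounds the integral over $B_r(o)\setminus B_s(o)$ by $C2^{-j(1-\alpha)}$. These bounds are summable. If $X$ is compact, the complement of $B_R(o)$ contributes at most $R^{2-N}\int k\leq C$, by Theorem \ref{meanbishop} and (P1).
\end{proof}

\begin{example}\label{examples}
(i) \emph{Higher means.} Consider $dt^2+f(t)^2g_{\mathbb S^{N-1}}$ for $t\in[0,2]$. Let $f$ be smooth and concave, and equal to $1-|t-1|$ for $|t-1|\geq\delta$. These metrics converge to the double of the unit ball as $\delta\to0$. They satisfy $\ric\geq k:=-f''/f\geq0$, and $\fint k\to N$. Since $k$ is supported on a set of volume $O(\delta)$, its $L^p$-norm is unbounded for every $p>1$. The quotient of the two sides of \eqref{sharp} tends to $\frac N{N-1}(2\omega_N/\sigma_N)^{2/N}$. This number tends to $1$ as $N\to\infty$, although the limit space is flat almost everywhere.

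(ii) \emph{The sign condition.} Join $j\geq2$ unit spheres by necks of size $\delta$, and let $k$ be the lowest Ricci eigenvalue. The necks contribute $O(\delta^{N-2})$ to $\int|k|$. So $\fint k\to N-1$ while the volume tends to $j\sigma_N$.

(iii) \emph{The diameter.} Close a cylinder of length $1$ and radius $\delta$ by two convex caps of size $\delta$, and let $k$ be the lowest Ricci eigenvalue. Then $\fint k$ is of order $\delta^{-1}$ and the volume is of order $\delta^{N-1}$. Hence the mean of $k$ alone does not bound the diameter, and Corollary \ref{myers} fails for exponents $\alpha<\frac1{N-1}$. Our exponent is therefore optimal for $N=3,4$. We do not know the optimal exponent for $N\geq5$.
\end{example}

\section{Stability}

\begin{theorem}\label{stability}
Let $(X_j,\de_j,\m_j)$ be compact noncollapsed $RCD(k_j,N)$ spaces with $k_j\geq0$, $\m_j(X_j)=\sigma_N$ and $\fint k_j\to N-1$. Then $X_j$ converges to $\mathbb S^N$ in the measured Gromov--Hausdorff sense.
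\end{theorem}

\begin{proof}
We may assume that the $k_j$ are Lipschitz. Since $N\alpha<2$, Corollary \ref{myers} bounds the diameters. By (P4), every subsequence has a further subsequence that converges to a noncollapsed $RCD(0,N)$ space $X$ of volume $\sigma_N$. We must show that $X=\mathbb S^N$.

\smallskip
\noindent\textbf{1.} Let $h_j$ and $\lambda_j$ solve \eqref{eqh} on $X_j$. Then \eqref{chain} implies $\fint h_j^2\to1$ and $\lambda_j\to1$. Since $h_j\geq1$, it follows that $\int|\lambda_jh_j^{6-2N}-1|\to0$. Put $w_j=\log v_j$. For $\psi\in W^{1,2}\cap L^\infty$ we test \eqref{eqh} with $\psi/v_j$ and obtain
\[
\int k_j\psi=n\lambda_j\int h_j^{6-2N}\psi+\gamma\int|\nabla w_j|^2\psi-\gamma\int\langle\nabla w_j,\nabla\psi\rangle .
\]
The choice $\psi=1$ shows that $\int|\nabla w_j|^2\to0$. Hence there are $e_j\to0$ with
\begin{equation}\label{weakk}
\Big|\int(k_j-n)\psi\Big|\leq e_j\big(\|\psi\|_{L^\infty}+\|\nabla\psi\|_{L^2}\big).
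\end{equation}

\smallskip
\noindent\textbf{2.} Let $f$ and $\psi>0$ be finite linear combinations of eigenfunctions on $X$. Let $f_j$ and $\psi_j$ be the corresponding combinations on $X_j$ given by (P4). Integration of \eqref{bochner} yields $\int|\Hess f_j|^2\leq\int(\Delta f_j)^2$. So $\psi_j|\nabla f_j|^2$ is bounded in $W^{1,2}\cap L^\infty$, and \eqref{weakk} applies to it. We test \eqref{bochner} with $\psi_j$, use $|\Hess f_j|^2\geq(\Delta f_j)^2/N$, and pass to the limit:
\begin{equation}\label{BE}
\frac12\int\Delta\psi\,|\nabla f|^2\geq\int\psi\Big(\frac{(\Delta f)^2}N+\langle\nabla f,\nabla\Delta f\rangle+(N-1)|\nabla f|^2\Big).
\end{equation}
Expansion in eigenfunctions extends \eqref{BE} to all $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$. For $0\leq\psi\in\A$ and $t>0$, the expansion of $e^{t\Delta}\psi+t$ converges uniformly together with its Laplacian. Letting $t\to0$ extends \eqref{BE} to all such $\psi$.

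\smallskip
\noindent\textbf{3.} Inequality \eqref{BE} is the Bakry--\'Emery condition $BE(N-1,N)$. Hence $X$ is $RCD(N-1,N)$ \cite{EKS,CaM}. A noncollapsed $RCD(N-1,N)$ space of volume $\sigma_N$ is isometric to $\mathbb S^N$ \cite{DPG,HM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inequality is Theorem \ref{meanbishop}, and round spheres give equality. Conversely, suppose that equality holds, and scale so that $\m(X)=\sigma_N$. Theorem \ref{stability}, applied to the constant sequence, gives $X=\mathbb S^N$. Then $k\leq N-1$ everywhere and $\fint k=N-1$. So $k=N-1$ almost everywhere.
\end{proof}

\begin{corollary}[Sphere theorem]\label{sphere}
There is $\epsilon(N)>0$ with the following property. If $X$ is compact and
\[
\int k\geq(1-\epsilon(N))\,(N-1)\,\sigma_N^{2/N}\,\m(X)^{(N-2)/N},
\]
then $X$ is homeomorphic to $\mathbb S^N$. If $X$ is a smooth manifold, it is diffeomorphic to $\mathbb S^N$.
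\end{corollary}

\begin{proof}
Otherwise there are counterexamples of volume $\sigma_N$ with $\epsilon\to0$. They converge to $\mathbb S^N$ by Theorem \ref{stability}. Noncollapsed $RCD(0,N)$ spaces that converge to a closed Riemannian $N$-manifold are eventually homeomorphic to it \cite{KM}, and diffeomorphic to it if they are smooth \cite[Theorem A.1.12]{CC}. This is a contradiction.
\end{proof}

\end{document}
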